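\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ds}{\widetilde{d\sigma}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\tr}{tr}

\title[Averages along four squares of primes]{Averages Along Four Squares of Primes: Improving and Sparse Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
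The representations of $\lambda$ as a sum of four squares of primes define an operator on $\Z^4$,
\[
\A_\lambda f(x)=\frac{\phi(\lambda)}{\lambda^2}\sum_{y\in\mathbb P^4\,:\,|y|^2=\lambda}(\log y_1)\cdots(\log y_4)\,f(x-y).
\]
We show that $\A^\ast f=\sup_\lambda|\A_\lambda f|$ is bounded on $\ell^p(\Z^4)$ if and only if $p>2$. We also obtain scale-free improving inequalities, $(r,s)$ sparse bounds for all $r>2$ and $s\ge 3/2$, and weighted inequalities. The maximal theorem for prime points on spheres was known in seven or more dimensions. The main step is a local smoothing inequality with a power saving for lattice spheres in four dimensions, where no such saving holds on $\ell^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\mathbb P$ for the primes and $\phi$ for the totient function. For $f:\Z^4\to\mathbb C$ and $\lambda\in\mathbb N$, put
\[
\A_\lambda f(x)=\frac{\phi(\lambda)}{\lambda^2}\sum_{y\in\mathbb P^4\,:\,|y|^2=\lambda}\ \prod_{i=1}^4(\log y_i)\,f(x-y),
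\qquad \A^\ast f=\sup_{\lambda}|\A_\lambda f|.
\]
When $\lambda\equiv4\pmod{24}$, the Hardy--Littlewood main term for the weighted number of representations has order $\lambda^2/\phi(\lambda)$, which explains the normalization. We find the exact range of $\ell^p$ spaces on which $\A^\ast$ is bounded, by way of improving and sparse inequalities.

Given a cube $Q\subset\Z^4$, let $3Q$ be its concentric triple and set
\[
\av f_{Q,r}=\Bigl(|Q|^{-1}\sum_{x\in Q}|f(x)|^r\Bigr)^{1/r}.
\]
For $R$ a power of two, let $\Lambda_R=\{\lambda\in\mathbb N: R^2/4<\lambda\le R^2\}$. The first result controls all the spheres of one scale at once.

\begin{theorem}\label{t:fixed}
Let $2<r<\infty$ and $1\le u<3r/2$. For every $R$, every cube $Q$ of side $R$, and every $f$,
\[
\Bigl\langle\sup_{\lambda\in\Lambda_R}|\A_\lambda f|\Bigr\rangle_{Q,u}\le C_{r,u}\av f_{3Q,r}.
\]
\end{theorem}

The second result combines the scales. A family $\mathcal S$ of cubes is \emph{sparse} if one can choose disjoint sets $G_Q\subset Q$, for $Q\in\mathcal S$, with $|G_Q|\ge|Q|/2$. We write $s'$ for the exponent dual to $s$.

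\begin{theorem}\label{t:sparse}
Let $2<r<\infty$ and $1<s'<3r/2$. For all finitely supported $f,g$ there is a sparse family $\mathcal S$ with
\[
|(\A^\ast f,g)|\le C_{r,s}\sum_{Q\in\mathcal S}\av f_{3Q,r}\av g_{Q,s}|Q|.
\]
In particular this holds for all $r>2$ and $s\ge3/2$.
\end{theorem}

\begin{corollary}\label{c:main}
The operator $\A^\ast$ is bounded on $\ell^p(\Z^4)$ if and only if $p>2$. For $2<p<3$ it is bounded on $\ell^p(w)$ for every weight $w\in A_{p/2}\cap RH_{3/(3-p)}$.
\end{corollary}

Here $A_p$ and $RH_p$ are the Muckenhoupt and reverse H\"older classes. By Calder\'on transference, the unweighted inequality holds for every measure preserving action of $\Z^4$.

The results pass to the probability averages $\A_\lambda f/\A_\lambda\one$ along any set of $\lambda$ on which $\A_\lambda\one$ is bounded below. The method of Hua \cite{Hua} gives such a lower bound for almost all $\lambda\equiv 4\pmod{24}$; see \cite{Four} for recent work on individual $\lambda$. Our upper bounds have no exceptional $\lambda$ and use no lower bound. We do not claim that the restriction $u<3r/2$ is optimal.

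\bigskip
For the primes in $\Z$, the maximal theorem is due to Bourgain \cite{B} and Wierdl \cite{W}, and the improving and sparse bounds to Han, Krause, Lacey and Yang \cite{HKLY}, whose paper is our starting point. For lattice spheres in $\Z^n$ with $n\ge5$, Magyar, Stein and Wainger \cite{MSW} found the sharp range $p>n/(n-2)$, and sparse bounds are in \cite{K,KLM}. Anderson, Cook, Hughes and Kumchev \cite{ACHK} joined the two subjects. They proved the maximal theorem for prime points on spheres, in the same range of $p$, when $n\ge7$. Anderson \cite{An} proved improving inequalities for these averages in high dimensions, and pointed out that sparse bounds were missing.

Four is the critical dimension. The minor arc estimate of \cite{MSW} saves a factor $R^{(4-n)/2}$ on $\ell^2$, and a point mass shows that nothing can be saved when $n=4$. For this reason even the case of full lattice spheres in $\Z^4$, conjectured by Hughes \cite{Hu}, is listed as open in \cite{HNW}. The primes require more than an $\ell^p$ bound for full spheres, because comparing the two operators loses $(\log R)^4$.

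\medskip
We majorize the primes by a sieve, in the manner of \cite{GT}. This costs a small power of $R$ on the minor arcs. Theorem~\ref{t:smooth} pays for it, by saving a power of $R$ for \emph{bounded} functions. Its proof uses Jutila's circle method \cite{J} with moduli that factor, an idea of Munshi \cite{Mu}. The new point is a dichotomy for the function $\lambda(x)$ that linearizes the supremum. Where $\lambda(x)$ is spread out modulo a prime factor of the modulus, we gain from the Loomis--Whitney inequality. Where it is concentrated, we gain by averaging over that prime. The scales are then assembled with stopping times, as in \cite{KLM,HKLY}.

\section{Preliminaries}

Let $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\sum_xf(x)e(x\cdot\xi)$. The denominator $\den\alpha$ of a rational number or vector is the least $q\ge1$ with $q\alpha$ integral. We write $\|\xi\|$ for the $\ell^\infty$ distance from $\xi$ to the nearest lattice point. The symbol $\E$ denotes the average over a finite set, or the mean of a periodic function. Estimates containing $\eps$ hold for every $\eps>0$. Implied constants may depend on $\eps$ and on the fixed exponents. Until the last proof of the paper, $p$ denotes a prime. We set
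\[
\av f^\ast_{Q,r}=\sup_{\text{cubes }Q'\supset Q}\av f_{Q',r}.
\]

For rational $t$ and $\beta$, the Gauss sum estimate reads
\begin{equation}\label{e:gauss}
|\E_{n\in\Z}\,e(tn^2+\beta n)|\le(2/\den t)^{1/2}\,\one_{\den\beta\,\mid\,\den t}.
\end{equation}

Let $\sigma_\lambda$ be the indicator of $\{y\in\Z^4:|y|^2=\lambda\}$, and let
\[
S_Rf=R^{-2}\max_{1\le\lambda\le R^2}|\sigma_\lambda\ast f|.
\]
Let $\ds$ be the Fourier transform of normalized surface measure on the unit sphere of $\mathbb R^4$. It and each of its derivatives are $O((1+|\zeta|)^{-3/2})$. For rational $\alpha$, put
\[
\Kl(q,\alpha,\lambda)=\sum_{t\in\mathbb Q/\Z\,:\,\den t=q}e(-\lambda t)\,\E_{y\in\Z^4}\,e(t|y|^2+\alpha\cdot y).
\]
This vanishes unless $q\alpha\in\Z^4$.

We quote three results. The first is Magyar's form of the Kloosterman refinement \cite[Lemma 1]{Ma}, with the Weil bound used there.

\begin{lemma}\label{l:magyar}
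There are a constant $c_0$ and a smooth function $\Psi$, supported in $[-\frac14,\frac14]^4$ and equal to one near the origin, such that uniformly in $\xi$,
\[
\widehat{\sigma_\lambda}(\xi)=c_0\lambda\sum_{q\le\sqrt\lambda}\ \sum_{\alpha\in q^{-1}\Z^4}\Kl(q,\alpha,\lambda)\Psi(q(\xi-\alpha))\,\ds(\sqrt\lambda(\xi-\alpha))+O(\lambda^{3/4+\eps}).
\]
If $q=2^jq_1$ with $q_1$ odd, then $|\Kl(q,\alpha,\lambda)|\lesssim q^{-3/2+\eps}\,2^{j/2}(q_1,\lambda)^{1/2}$.
\end{lemma}

The second is the Strichartz inequality of Bourgain and Demeter \cite{BD} on the four-dimensional torus. From now on $\Omega=[-3R,3R]^4\cap\Z^4$.

\begin{lemma}\label{l:BD}
If $f$ is supported on $\Omega$, then
\[
\Bigl\|\sum_yf(y)e(t|y|^2+\xi\cdot y)\Bigr\|_{L^3(\mathbb T^5,\,dt\,d\xi)}\lesssim R^\eps\|f\|_2 .
\]
\end{lemma}

The third is the fundamental lemma for the beta sieve \cite[Lemma 6.8]{FI}, in sieve dimension four. We will use the fact that the weights do not depend on $g$.

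\begin{lemma}\label{l:sieve}
Let $z\ge2$ and $D=z^{37}$. There are weights $|\rho_d|\le1$, supported on $d\le D$, with $\rho_1=1$ and $\sum_{d\mid n}\rho_d\ge0$ for all $n\mid\prod_{p<z}p$, and with the following property. If $g$ is multiplicative, $0\le g(p)<1$, and
\[
\prod_{w\le p<z}(1-g(p))^{-1}\le K_0\Bigl(\frac{\log z}{\log w}\Bigr)^4\qquad(2\le w<z),
\]
then
\[
0\le\sum_{d\mid\prod_{p<z}p}\rho_dg(d)\le(1+K_0^{10})\prod_{p<z}(1-g(p)).
\]
\end{lemma}

(The sum is non-negative because it is an average of the sums $\sum_{d\mid n}\rho_d$.)

Finally, we record the size of the theta function. For each $t\in\mathbb T$ fix an approximation $t=a/q+\beta$ with $(a,q)=1$, $q\le R$ and $|\beta|\le1/(qR)$. Put
\[
h(t)=q(1+R^2|\beta|)\le2R,\qquad I_H=\{t:H\le h(t)<2H\},
\]
where $H\le 2R$ is a power of two. Each $q<2H$ contributes measure at most $4H/R^2$ to $I_H$, so $|I_H|\lesssim H^2/R^2$. Fix a smooth $\psi$ with $\one_{[-2,2]}\le\psi\le\one_{[-3,3]}$. Then for $\xi\in\mathbb T$,
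\begin{equation}\label{e:theta}
\Bigl|\sum_{n\in\Z}\psi\Bigl(\frac n{3R}\Bigr)e(tn^2+\xi n)\Bigr|\lesssim\frac R{h(t)^{1/2}}\Bigl(1+\frac{R\|q\xi\|}{h(t)}\Bigr)^{-1}.
\end{equation}
Indeed, Poisson summation modulo $q$ gives a sum over $k\in\Z$ of Gauss sums times the integrals $\int\psi(x/3R)e(\beta x^2+(\xi-k/q)x)\,dx$. By van der Corput's lemma and integration by parts, these are $O(R(1+R^2|\beta|)^{-1/2}(1+R|q\xi-k|/h(t))^{-2})$.

\section{Approximating Multipliers}

Fix $0<\gamma\le10^{-7}$ and $0<\gamma'<\gamma/4$; they are chosen in Lemma~\ref{l:high}. Let $R$ be large and $\lambda\in\Lambda_R$. Let $P$ be the largest power of two not exceeding $R^\gamma$, and let $D=z^{37}=R^{\gamma'}$. Let $\mathcal P$ be the product of the primes in $(p_0,z)$, where $p_0$ is a large absolute constant. Write $\chi_d(y)=\one_{d\mid y_1y_2y_3y_4}$, and define
\[
\nu=(\log R)^4\sum_{d\mid\mathcal P}\rho_d\chi_d,\qquad
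W_\lambda=\frac{\phi(\lambda)}{\lambda^2}\,\nu\sigma_\lambda,\qquad
W'_\lambda=\frac{(\log R)^4}\lambda\,\sigma_\lambda\one_{\min|y_i|<z}.
\]
We have $\nu\ge0$, and $\nu(y)=(\log R)^4$ if all the $y_i$ are primes of size at least $z$. Hence
\begin{equation}\label{e:major}
\A_\lambda f\le W_\lambda\ast f+W'_\lambda\ast f\qquad(f\ge0).
\end{equation}
The divisor bound for sums of two squares gives
\begin{equation}\label{e:W'}
\|W'_\lambda\|_1\lesssim zR^{-1+\eps}.
\end{equation}
Since $\chi_d$ has period $d$, Cauchy--Schwarz and Parseval give
\begin{equation}\label{e:nu}
\nu(y)=\sum_{\den\beta\le D}\nu_\beta\,e(\beta\cdot y),\qquad\sum_\beta|\nu_\beta|\le D^3(\log R)^4.
\end{equation}

If the period of $F:\Z^4\to\mathbb C$ is a power of $p$, put
\[
\Sg_p(F)=\sum_{j\ge0}\ \sum_{\den t=p^j}e(-\lambda t)\,\E_yF(y)e(t|y|^2)
=\lim_{j\to\infty}p^j\,\E_yF(y)\one_{|y|^2\equiv\lambda\ (p^j)},
\]
where $t\in\mathbb Q/\Z$. The series converges by \eqref{e:gauss}, and $\Sg_p$ is a positive functional. For odd $p$ and $\den t=p^j$ we have $\E_ye(t|y|^2)=p^{-2j}$. Thus, for all $p$,
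\begin{equation}\label{e:Sp1}
\Sg_p(1)=1+p^{-1}\one_{p\mid\lambda}+O(p^{-2}).
\end{equation}
Expand $\chi_p$ by inclusion and exclusion into products of the functions $\one_{p\mid y_i}$. Each of these functions is an average of characters, so \eqref{e:gauss} gives, for all rational $\alpha$,
\begin{equation}\label{e:chi}
|\E_y\chi_p(y)e(t|y|^2+\alpha\cdot y)|\lesssim\min\{p^{-2j},\,p^{-1-3j/2}\},\qquad\den t=p^j.
\end{equation}
Consequently $g(p):=\Sg_p(\chi_p)/\Sg_p(1)=4/p+O(p^{-3/2})$ for large $p$, uniformly in $\lambda$. We choose $p_0$ so that $\Sg_p(1)\ge\frac12$ and $g(p)\le\frac12$ for $p>p_0$.

Define $\Sg$ on all periodic functions by linearity and the rule $\Sg(\prod_pF_p)=\prod_p\Sg_p(F_p)$. By the Chinese remainder theorem, $\Sg(e(\alpha\cdot y))=\sum_q\Kl(q,\alpha,\lambda)$. The arithmetic coefficients of our multipliers are
\[
c_\lambda(\alpha)=c_0\frac{\phi(\lambda)}\lambda\,\Sg\bigl(\nu(y)e(\alpha\cdot y)\bigr).
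\]
As in \cite{ACHK}, they are indexed by the frequency $\alpha$, with the whole singular series inside each one.

\begin{lemma}\label{l:coef}
For each $m\ge1$ there are functions $v_i$ on $\{\alpha\in\mathbb Q^4/\Z^4:\den\alpha=m\}$, independent of $\lambda$ and $R$, such that on this set
\begin{equation}\label{e:split}
c_\lambda(\alpha)=\sum_ib_i(\lambda)v_i(\alpha),\qquad|b_i(\lambda)|\lesssim m^\eps,\qquad\sum_i\|v_i\|_\infty\lesssim m^{-1+\eps}.
\end{equation}
Moreover,
\begin{equation}\label{e:c2}
\sum_{\den\alpha=m}|c_\lambda(\alpha)|^2\lesssim m^{1+\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sg_m$ be the product of the functionals $\Sg_p$ over $p\mid m$. Separating these primes from the others, we get
\[
c_\lambda(\alpha)=\sum_{d\mid(m,\mathcal P)}b_d\,\Sg_m\bigl(\chi_d(y)e(\alpha\cdot y)\bigr),
\]
where
\[
b_d=c_0\frac{\phi(\lambda)}\lambda\prod_{p\nmid m}\Sg_p(1)\cdot(\log R)^4\,V_d,\qquad
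V_d=\sum_{d'\mid\mathcal P,\ (d',m)=1}\rho_{dd'}\,g(d').
\]
Let $\omega$ be the number of primes dividing $m$. Change each $g(p)$ with $p\mid(m,\mathcal P)$ to a value $x_p\in\{0,\frac12\}$, and set $g(p)=0$ for $p\le p_0$. Lemma~\ref{l:sieve} applies with $K_0\lesssim2^\omega$, and gives
\[
0\le\sum_{d\mid(m,\mathcal P)}V_d\prod_{p\mid d}x_p\lesssim C^\omega(\log z)^{-4}.
\]
Taking differences in the variables $x_p$ isolates $V_d$, at the cost of a factor $4^\omega$. Together with \eqref{e:Sp1}, this shows that $|b_d|\lesssim m^\eps$.

For \eqref{e:split}, let $i=(d,t)$, where $d$ is a squarefree divisor of $m$ and every prime factor of $\den t$ divides $m$. Put
\[
b_i(\lambda)=\one_{d\mid\mathcal P}\,b_d\,e(-\lambda t),\qquad v_i(\alpha)=\E_y\chi_d(y)e(t|y|^2+\alpha\cdot y).
\]
The mean $v_i(\alpha)$ is a product of local factors. Suppose that $p^k$ and $p^j$ exactly divide $m$ and $\den t$. The factor at $p$ vanishes if $k>\max\{j,1\}$, by periodicity. It is $O(1/p)$ if $j=0$, and is always $O(p^{-2j})$, by \eqref{e:gauss} and \eqref{e:chi}. The sum of these bounds over the $p$-component of $t$ is $O(p^{-k})$. Hence $\sum_i\|v_i\|_\infty\le C^\omega/m$.

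For \eqref{e:c2}, we first show that if $p^l$ is the greatest common divisor of $p^k$ and the coordinates of $b\in\Z^4$, then
\begin{equation}\label{e:ball}
\Sg_p(\one_{y\equiv b\ (p^k)})\le p^{-4k}\sum_{j\ge0}\sum_{\den t=p^j}\bigl|\E_ne(tp^{2k}|n|^2+2tp^kb\cdot n)\bigr|\lesssim p^{l-3k}.
\end{equation}
By \eqref{e:gauss} the double sum is $O(p^{2k})$, which suffices if $p^k\mid2b$. If $p^k\nmid2b$, then \eqref{e:gauss} shows that the mean vanishes unless $p^j\le2p^{k+l}$, and \eqref{e:ball} follows again. Now let $\chi$ be $1$ or $\chi_p$. Parseval's identity, positivity, and two uses of \eqref{e:ball} give
\begin{align*}
\sum_{\den\alpha\mid p^k}\bigl|\Sg_p(\chi(y)e(\alpha\cdot y))\bigr|^2
&\le p^{4k}\sum_{b\bmod p^k}\Sg_p(\one_{y\equiv b\ (p^k)})^2\\
&\lesssim\sum_{l=0}^kp^{k+l}\,\Sg_p(\one_{y\equiv0\ (p^l)})\lesssim p^k.
\end{align*}
Multiply over $p\mid m$ and sum over $d$.
\end{proof}

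Let $\eta$ be smooth on $\mathbb R^4$, with $\one_{|\zeta|\le1}\le\eta\le\one_{|\zeta|\le2}$. Put $\eta_1=\eta$, and $\eta_B(\zeta)=\eta(\zeta/B)-\eta(2\zeta/B)$ for $B=2,4,\dots$. For powers of two $M,B\le P$, define
\begin{align*}
\widehat{\Pi_R}(\xi)&=\sum_{\den\alpha\le P}\eta\bigl(R(\xi-\alpha)/P\bigr),\\
\widehat{L^{M,B}_\lambda}(\xi)&=\sum_{M/2<\den\alpha\le M}c_\lambda(\alpha)\,\ds(\sqrt\lambda(\xi-\alpha))\,\eta_B(R(\xi-\alpha)).
\end{align*}
Here $\alpha\in\mathbb Q^4$, and the summands have disjoint supports. Set $L^{M,B}_\lambda=0$ if $M$ or $B$ exceeds $P$. For every $A$,
\begin{equation}\label{e:Pi}
|\Pi_R(x)|\lesssim_AP^9R^{-4}(1+P|x|/R)^{-A}.
\end{equation}

\begin{theorem}\label{t:approx}
If $\lambda\in\Lambda_R$ and $x$ lies in a cube $Q$ of side $R$, then
\begin{gather}
\Bigl|W_\lambda\ast\Pi_R\ast f(x)-\sum_{M,B}L^{M,B}_\lambda\ast f(x)\Bigr|\lesssim\av f^\ast_{Q,1},\label{e:approx}\\
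|L^{M,B}_\lambda\ast f(x)|\lesssim M^{1+\eps}B^{1/2}\av f^\ast_{Q,2}.\label{e:Linf}
\end{gather}
With the supremum taken over all scales,
\begin{equation}\label{e:L2}
\Bigl\|\sup_\lambda|L^{M,B}_\lambda\ast f|\Bigr\|_2\lesssim M^{-1/2+\eps}B^{-1}\|f\|_2.
\end{equation}
Finally, $\|W_\lambda\|_1\lesssim1$ and $\A_\lambda\one\lesssim1$.
\end{theorem}

\begin{proof}
Let $\xi=\alpha+\zeta$, with $\den\alpha\le PD$ and $|\zeta|\le2P/R$, and apply Lemma~\ref{l:magyar}. We have $\sum_{q>T}\max_{\alpha'}|\Kl(q,\alpha',\lambda)|\lesssim R^\eps T^{-1/2+\eps}$, so the moduli $q>R^{1/2}$ contribute $O(R^{-1/4+\eps})$ to the double sum. For $q\le R^{1/2}$, every $\alpha'\in q^{-1}\Z^4$ other than $\alpha$ has $|\xi-\alpha'|\ge R^{-2/3}$. By the decay of $\ds$, these terms contribute $O(R^{-1/2+\eps})$. In the remaining terms $\Psi=1$. Completing the sum over $q$ gives
\[
\widehat{\sigma_\lambda}(\alpha+\zeta)=c_0\lambda\,\Sg(e(\alpha\cdot y))\,\ds(\sqrt\lambda\zeta)+O(\lambda R^{-1/4+\eps}).
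\]
By \eqref{e:nu}, it follows that for $\den\alpha\le P$,
\[
\widehat{W_\lambda}(\alpha+\zeta)=c_\lambda(\alpha)\,\ds(\sqrt\lambda\zeta)+O(R^{-1/5}).
\]
At $\alpha=\zeta=0$ this gives $\|W_\lambda\|_1\lesssim1$. Then $\A_\lambda\one\lesssim1$ by \eqref{e:major} and \eqref{e:W'}.

The operator in \eqref{e:approx} thus has a multiplier of size $O(R^{-1/5})$, supported on a set of measure $O(P^9R^{-4})$. So its kernel is $O(R^{-4})$. For $|x|\ge2R$, both $W_\lambda\ast\Pi_R$ and $\sum_{M,B}L^{M,B}_\lambda$ obey the bound \eqref{e:Pi}. The kernel is therefore $O(R^{-4}(1+|x|/R)^{-5})$, which proves \eqref{e:approx}.

Apply Plancherel's theorem to $\widehat{L^{M,B}_\lambda}$ and its derivatives of order at most three. Each derivative costs a factor $R$, so by \eqref{e:c2},
\[
\sum_x(1+|x|/R)^6|L^{M,B}_\lambda(x)|^2\lesssim M^{2+\eps}B^{-3}(B/R)^4.
\]
Cauchy--Schwarz gives \eqref{e:Linf}.

For \eqref{e:L2}, fix $M/2<m\le M$. Let $\mathfrak N_m$ be the set of points within $1/(4M^2)$ of a fraction with denominator $m$. These sets are disjoint. Extend $v_i$ to be constant on each component of $\mathfrak N_m$ and zero elsewhere, and put $\widehat{f_i}=v_i\widehat f$. The part of $L^{M,B}_\lambda\ast f$ with denominator $m$ is $\sum_ib_i(\lambda)\,k_{\sqrt\lambda,R}\ast f_i$, where
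\[
\widehat{k_{\rho,R}}(\xi)=\sum_{\alpha\in m^{-1}\Z^4}\ds(\rho(\xi-\alpha))\,\eta_B(R(\xi-\alpha)).
\]
We claim that the maximal operator of these kernels, over $R/2\le\rho\le R$ and all $R$ with $P\ge M,B$, has $\ell^2$ norm $O(1/B)$.

If $B=1$, the kernel is supported on $m\Z^4$ and is $O((m/R)^4(1+|x|/R)^{-5})$. The claim is then the Hardy--Littlewood theorem on each coset of $m\Z^4$. If $B\ge2$, the multiplier is $O(B^{-3/2})$, its derivative in $\rho$ is $O(B^{-1/2}/R)$, and its supports have bounded overlap as $R$ varies. The claim then follows from Plancherel's theorem and the inequality $\sup_\rho|F(\rho)|^2\le|F(R)|^2+2\int_{R/2}^R|FF'|$.

By \eqref{e:split}, the left side of \eqref{e:L2} is at most a constant times $B^{-1}\sum_mm^{-1+\eps}\|\widehat f\|_{L^2(\mathfrak N_m)}$. Cauchy--Schwarz in $m$ finishes the proof.
\end{proof}

\section{Local Smoothing}

Fix $0<\kappa\le10^{-7}$ and put $N=R^\kappa$. Let $\mathfrak M\subset\mathbb T^4$ be the set of points within $N/R$ of a fraction with denominator at most $N$.

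\begin{theorem}\label{t:smooth}
If $f$ is supported on $\Omega$, then
\[
\av{S_Rf}_{\Omega,1}\lesssim R^\eps\Bigl(N^{-1/16}\av f_{\Omega,2}+R^{-2}\|\widehat f\|_{L^2(\mathfrak M)}\Bigr)+R^{-10^{-5}}\|f\|_\infty.
\]
\end{theorem}

We may assume that $R$ is large. Put
\[
X=RN,\qquad X_1=R^{1/18000},\qquad X_2=X_1^{600}=R^{1/30},\qquad X_3=X/(X_1X_2).
\]
Choose primes $p_i\in(X_i,2X_i]$ uniformly and independently. Let $q=p_1p_2p_3$, and choose $a$ uniformly among the units modulo $q$. Define
\[
U_tf(x)=\sum_yf(y)e(t|x-y|^2),\qquad J_\lambda f=\E_q\E_a\,e(-a\lambda/q)U_{a/q}f.
\]
Thus $J_\lambda f$ is Jutila's approximation to $\sigma_\lambda\ast f=\int_{\mathbb T}e(-\lambda t)U_tf\,dt$. Since $N^4X_1^{-1/2}\le R^{-2\cdot10^{-5}}$, the theorem follows from the next two lemmas. In both, $f$ is supported on $\Omega$ and the maximum is over $1\le\lambda\le R^2$.

\begin{lemma}\label{l:jutila}
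$\displaystyle\bigl\langle R^{-2}\max_\lambda|\sigma_\lambda\ast f-J_\lambda f|\bigr\rangle_{\Omega,2}\lesssim R^{\eps-2}\bigl(N^{-1/16}\|f\|_2+\|\widehat f\|_{L^2(\mathfrak M)}\bigr).$
\end{lemma}

\begin{lemma}\label{l:core}
$\displaystyle\bigl\langle R^{-2}\max_\lambda|J_\lambda f|\bigr\rangle_{\Omega,1}\lesssim R^\eps N^4X_1^{-1/2}\|f\|_\infty.$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:jutila}]
Let $\Delta(n)=\E_q\E_a\,e(an/q)$. Evaluating the Ramanujan sums gives
\[
\Delta(n)=\prod_{i=1}^3\E_{p_i}\Bigl(\one_{p_i\mid n}-\frac{\one_{p_i\nmid n}}{p_i-1}\Bigr).
\]
An integer $0<|n|\le R^3$ has $O(1)$ prime factors larger than $X_1$, so $|\Delta(n)|\lesssim R^\eps/X$ for such $n$. Put
\[
k(t)=\sum_{n\ne0}\psi\Bigl(\frac n{100R^2}\Bigr)\Delta(n)e(-nt).
\]
Then $\|k\|_2\lesssim R^\eps/N$. Also $|k(t)+1|\lesssim\E_q\E_a\,R^2(1+R^2\|t-a/q\|)^{-2}$. The fractions $a/q$ are $(8X)^{-2}$-separated and each has probability $O(R^\eps X^{-2})$, so $\|k\|_\infty\lesssim R^\eps$. On $\Omega$ we have
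\[
J_\lambda f-\sigma_\lambda\ast f=\int_{\mathbb T}k(t)e(-\lambda t)U_tf\,dt.
\]
For $x\in\Omega$ we may multiply the kernel of $U_t$ by $\prod_i\psi((x_i-y_i)/3R)$. Then Cauchy--Schwarz, Plancherel's theorem and \eqref{e:theta} give
\begin{equation}\label{e:IH}
\sum_{x\in\Omega}\Bigl(\int_{I_H}|k(t)||U_tf(x)|\,dt\Bigr)^2\lesssim R^{4+\eps}\min\Bigl\{1,\frac{R^2}{H^2N^2}\Bigr\}\int_{\mathbb T^4}|\widehat f|^2\delta_H,
\end{equation}
where
\[
\delta_H(\xi)=\frac1H\sum_{1\le n<2H}\Bigl(1+\frac{R\|n\xi\|}H\Bigr)^{-1}\le2.
\]
Let $K=N^{1/8}$. If $H\ge R/K^4$, the minimum in \eqref{e:IH} is at most $1/N$. There are $O(\log R)$ values of $H$. So it is enough to show that if $H<R/K^4$ and $\delta_H(\xi)>3/K$, then $\xi\in\mathfrak M$.

Under these assumptions, at least $H/K$ integers $1\le n<2H$ satisfy $\|n\xi\|\le\theta$, where $\theta=KH/R\le K^{-3}$. If $H\le K^3$, any one of them shows that $\xi\in\mathfrak M$. Suppose that $H>K^3$. For a coordinate $\xi_i$, choose a reduced fraction $b/d$ with $d\le2H$ and $|d\xi_i-b|\le1/(2H)$. Our integers satisfy $\|nb/d\|\le\theta+1/d$, so there are $O(H(\theta+1/d))$ of them. This forces $d\lesssim K$. As $n<2H$ runs through a class modulo $d$, the point $n\xi_i\in\mathbb T$ moves in steps of length $|d\xi_i-b|$, through a total distance of at most one. Hence
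\[
H/K\lesssim d\,(1+\theta/|d\xi_i-b|),
\]
and so $|d\xi_i-b|\lesssim K^3/R$. Therefore $\xi$ is within $O(K^3/R)$ of a fraction with denominator $O(K^4)$, and $\xi\in\mathfrak M$.
\end{proof}

The proof of Lemma~\ref{l:core} needs two facts over a finite field. If $n$ is odd and $(c,n)=1$, let $V_{c/n}$ be the unitary operator on $\ell^2((\Z/n\Z)^4)$ with kernel $n^{-2}e(c|x-y|^2/n)$. For an odd prime $p$ and a function $\mu:\F_p^4\to\F_p$, define the contraction
\[
T_\mu\varphi(x)=\E_{b\in\F_p^\times}\,e(-b\mu(x)/p)\,V_{b/p}\varphi(x).
\]
The first fact is a finite field form of Kato smoothing.

\begin{lemma}\label{l:field}
\textup{(1)} If $v\in\F_p^4$ and $v\cdot v\ne0$, then for every $\mu$ and every $c\in\F_p$,
\[
\sum_{x\,:\,v\cdot x=c}|T_\mu\varphi(x)|^2\le\frac2{p-1}\|\varphi\|_2^2.
\]
\textup{(2)} If $\mu$ never vanishes, then $\E_{w\in\F_p^4}\|T_\mu(\varphi(\cdot-w))\|_2^2\lesssim p^{-1}\|\varphi\|_2^2$.
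\end{lemma}

\begin{proof}
(1) Write points as $sv+y$ with $y\in v^\perp$, so that the hyperplane is $s=s_0$. The quadratic form is non-degenerate on $v^\perp$, so the factor of $V_{b/p}$ acting on $y$ is unitary. By Cauchy--Schwarz in $b$, the sum is at most
\[
\sum_{y\in v^\perp}\frac1{p(p-1)}\sum_{b\in\F_p}\Bigl|\sum_s\varphi(sv+y)\,e\bigl(b(v\cdot v)(s-s_0)^2/p\bigr)\Bigr|^2.
\]
Now use Parseval's identity in $b$, noting that $s\mapsto(s-s_0)^2$ is at most two-to-one.

(2) For a constant $c\ne0$, the operator $T_c$ is a convolution with multiplier $\E_b\,e(-(bc+\overline{4b}\,|\xi|^2)/p)$. By Weil's bound its norm is $O(p^{-1/2})$. The average in question equals $p^{-4}\sum_x\|T_{\mu(x)}\varphi\|_2^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:core}]
Let $|f|,|g|\le\one_\Omega$, and let $\lambda:\Omega\to\{1,\dots,R^2\}$ be arbitrary. Since $q>X$, the cube $\Omega$ embeds in $(\Z/q\Z)^4$, and we extend $f$ and $g$ by zero. Put
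\[
\Phi_q(g)=\E_a\sum_{x\in\Omega}\overline{g(x)}\,e(-a\lambda(x)/q)\,V_{a/q}f(x).
\]
Then $\sum_x\overline{g(x)}J_{\lambda(x)}f(x)=\E_q\,q^2\Phi_q(g)$, so it suffices to prove
\begin{equation}\label{e:goal}
\E_q|\Phi_q(g)|\lesssim R^{2+\eps}X^2X_1^{-1/2}.
\end{equation}
For a factorization $q=pn$, we have $a/q\equiv b/p+c/n \pmod 1$, where $b$ and $c$ are independent uniformly distributed units. Correspondingly, $V_{a/q}=V_{b/p}\otimes V_{c/n}$.

Partition $\Omega$ into \emph{cells} according to the value of $(x,\lambda(x))$ modulo $p_2$. Call a cell \emph{null} if $p_2\mid\lambda(x)$ on it. Call any other cell \emph{light} if it has at most $X_1^{-72}(R/X_2)^4$ points, and \emph{heavy} if it has more. Split $g=g_0+g_1+g_2$ into its null, light and heavy parts. This splitting depends on $p_2$, but not on $p_1$ or $p_3$.

\smallskip
\emph{Null cells.} Each $\lambda(x)$ is divisible by $O(1)$ of the primes $p_2$. Hence $\E\|g_0\|_2^2\lesssim R^{4+\eps}/X_2$. Since $|\Phi_q(g_0)|\le\|f\|_2\|g_0\|_2$, the bound \eqref{e:goal} holds for $g_0$.

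\smallskip
\emph{Light cells.} Take $p=p_1$ and $n=p_2p_3$. Partition the light cells into \emph{blocks} according to the value of $(x,\lambda(x))$ modulo $n$. The blocks do not depend on $p_1$.

For a class $w\in(\Z/n\Z)^4$, the set $\{x\in\Omega:x\equiv w\}$ embeds in $\F_p^4$. Let $\mu_w$ agree with $\lambda$ modulo $p$ on its image. Let $\varphi_{c,w}\in\ell^2(\F_p^4)$ be the slice at $w$ of $(I\otimes V_{c/n})f$. Then
\[
\Phi_q(g_1)=\E_c\sum_w\Bigl(\varphi_{c,w},\ T_{\mu_w}^\ast\bigl[g_1\,e(c\lambda/n)\one_{x\equiv w}\bigr]\Bigr),\qquad\sum_w\|\varphi_{c,w}\|_2^2=\|f\|_2^2.
\]
Apply Cauchy--Schwarz, and extend the average over $c$ to all residues modulo $n$. The operator $T_{\mu_w}$ does not depend on $c$, so orthogonality separates the values of $\lambda$ modulo $n$. We obtain
\begin{equation}\label{e:blocks}
|\Phi_q(g_1)|^2\lesssim R^4\sum_{\mathcal B}\|T_{\mu_w}^\ast(g\one_{\mathcal B})\|_2^2,
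\end{equation}
where the sum is over blocks and $w$ is the class containing $\mathcal B$. Each summand is at most $|\mathcal B|$.

Two points of a block differ by $nk$, where $k\in\Z^4\cap[-X_1,X_1]^4$. Call the block \emph{flat} if these vectors $k$ do not span $\mathbb Q^4$. They are then orthogonal to an integer vector $v\ne0$ with $|v|\lesssim X_1^3$. The positive integer $|v|^2$ is divisible by $O(1)$ of the primes $p_1$, and for all the others Lemma~\ref{l:field}(1) applies. So a flat block satisfies
\[
\E_{p_1}\|T_{\mu_w}^\ast(g\one_{\mathcal B})\|_2^2\lesssim R^\eps X_1^{-1}|\mathcal B|.
\]

We next show that few points lie in the other blocks. Fix $p_2$. If the block of $x$ is not flat, there are linearly independent integer vectors $k_1,\dots,k_4\in[-X_1,X_1]^4$ such that, with $k_0=0$, the five points
\[
\pi_i(x,p_3)=x+p_2p_3k_i,\qquad0\le i\le4,
\]
lie in a single light cell $\mathcal C$. Fix $\mathcal C$ and the $k_i$, and regard each $\pi_i$ as a linear map from $\mathbb Q^5$ to $\mathbb Q^4$. Their kernels are spanned by the vectors $(-p_2k_i,1)$, which form a basis of $\mathbb Q^5$. In that basis, the Loomis--Whitney inequality \cite{LW} says that $|\Sigma|^4\le\prod_i|\pi_i\Sigma|$ for every finite $\Sigma\subset\mathbb Q^5$. So there are at most $|\mathcal C|^{5/4}$ such pairs $(x,p_3)$. On average over $p_3$, the number of points in blocks that are not flat is therefore at most a constant times
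\[
\frac{\log R}{X_3}\,X_1^{16}\sum_{\mathcal C\text{ light}}|\mathcal C|^{5/4}
\lesssim R^{4+\eps}X_1^{16}X_1^{-18}\frac R{X_2X_3}\le R^{4+\eps}X_1^{-1}.
\]
Now \eqref{e:blocks} gives $\E_q|\Phi_q(g_1)|^2\lesssim R^{8+\eps}X_1^{-1}$, and \eqref{e:goal} holds for $g_1$.

\smallskip
\emph{Heavy cells.} Fix $n=p_1p_3$, and let $p=p_2$ vary. Each class of $\Omega$ modulo $p$ contains $O(X_1^{72})$ heavy cells. So $g_2$ splits into $O(X_1^{72})$ pieces, on each of which $\lambda(x)\bmod p$ is a nowhere vanishing function $\mu_p$ of $x\bmod p$. Such a piece contributes at most $\|g\|_2\|(T_{\mu_p}\otimes I)f\|_2$ to $|\Phi_q|$. We will show that, for any choice of nowhere vanishing functions $\mu_p$,
\begin{equation}\label{e:heavy}
\E_p\|(T_{\mu_p}\otimes I)f\|_2^2\lesssim R^\eps X^4X_2^{-1/4}.
\end{equation}
This gives \eqref{e:goal} for $g_2$, because $X_1^{72}X_2^{-1/8}=X_1^{-3}$.

Let $\mathcal K=\Z^4\cap(-X_2/2,X_2/2)^4$. For $w\in\Z^4\cap[0,n)^4$, the function $f_w(k)=f(w+nk)$ is supported on $\mathcal K$ and does not depend on $p$. The map $k\mapsto w+nk\bmod p$ induces an isometry $\iota_{p,w}:\ell^2(\mathcal K)\to\ell^2(\F_p^4)$, and
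\[
\|(T_{\mu_p}\otimes I)f\|_2^2=\sum_w\bigl(A_p(w)f_w,f_w\bigr),\qquad
A_p(w)=\iota_{p,w}^\ast T_{\mu_p}^\ast T_{\mu_p}\iota_{p,w}.
\]
The $A_p(w)$ are positive contractions on the single space $\ell^2(\mathcal K)$, and $A_p(w)$ depends only on $w$ modulo $p$. Let $\overline A_p$ be its mean over a period. Lemma~\ref{l:field}(2) gives $\|\overline A_p\|\lesssim1/X_2$. Put
\[
Y(w)=\E_p\bigl(A_p(w)-\overline A_p\bigr).
\]
Expand $\tr Y(w)^{16}$ as an average over $16$-tuples of primes. Each term is $O(X_2^4)$, and has period at most $(2X_2)^{16}$ in $w$. If some prime occurs exactly once, the term has mean zero by the Chinese remainder theorem. Since $n\ge X_2^{24}$, its average over $[0,n)^4$ is then $O(X_2^4X_2^{-8})$. The remaining tuples form a proportion $O(R^\eps X_2^{-8})$ of all tuples. As $Y(w)$ is self-adjoint,
\[
\E_w\|Y(w)\|^{16}\le\E_w\tr Y(w)^{16}\lesssim R^\eps X_2^{-4}.
\]
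At this point we use that $f$ is bounded: $\|f_w\|_2^2\lesssim X_2^4$ for \emph{every} $w$. The left side of \eqref{e:heavy} is therefore at most a constant times
\[
n^4X_2^4\bigl(X_2^{-1}+\E_w\|Y(w)\|\bigr)\lesssim R^\eps X^4X_2^{-1/4}.\qedhere
\]
\end{proof}

\begin{remark}
The last step says that a local pattern of $f$ cannot be tied to its position modulo many different primes. The same principle underlies Tao's entropy decrement argument \cite{T}. A moment of bounded order is what gives the power saving here.
\end{remark}

\section{Fixed Scale}

We begin with an improving inequality that loses $R^\eps$.

\begin{lemma}\label{l:23}
If $f$ is supported on $\Omega$, then $\av{S_Rf}_{\Omega,3}\lesssim R^\eps\av f_{\Omega,2}$.
\end{lemma}

\begin{proof}
Let $\Theta(t,\xi)$ be the sum in Lemma~\ref{l:BD}, so that $|U_tf(x)|=|\Theta(t,-2tx)|$. Let $t=a/q+\beta\in I_H$. The integers $|d|\le12R$ with $\|td\|\le1/R$ satisfy $\|ad/q\|\le13/q$, so they lie in $O(1)$ classes modulo $q$. In each class, $td$ moves in steps of length $q|\beta|$ through a bounded distance. The number of these integers is thus at most a constant times
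\[
\min\Bigl\{\frac Rq,\ 1+\frac1{Rq|\beta|}\Bigr\}\lesssim\frac RH.
\]
It follows that a cube of side $1/R$ in $\mathbb T^4$ contains $-2tx$ for $O((R/H)^4)$ points $x\in\Omega$. Since $\Theta(t,\cdot)$ has degree at most $3R$ in each variable, $|\Theta(t,\cdot)|^3$ is dominated by its convolution with $CR^4(1+R\|\xi\|)^{-5}$. Hence
\[
\av{U_tf}_{\Omega,3}^3\lesssim(R/H)^4\int_{\mathbb T^4}|\Theta(t,\xi)|^3\,d\xi.
\]
By H\"older's inequality in $t$ and Lemma~\ref{l:BD},
\[
\Bigl\langle\int_{I_H}|U_tf|\,dt\Bigr\rangle_{\Omega,3}^3\lesssim|I_H|^2(R/H)^4\|\Theta\|_3^3\lesssim R^\eps\|f\|_2^3.
\]
Sum over $H$, and use $S_Rf\le R^{-2}\int_{\mathbb T}|U_tf|\,dt$.
\end{proof}

The parts of \eqref{e:major} not covered by Theorem~\ref{t:approx} form the High term
\[
\mathcal H_Rf=\max_{\lambda\in\Lambda_R}\bigl(|W_\lambda\ast(f-\Pi_R\ast f)|+|W'_\lambda\ast f|\bigr).
\]

\begin{lemma}\label{l:high}
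Let $2<r<\infty$ and $2\le u<3$. One can choose $\gamma,\gamma'$ and $\delta>0$ so that for all cubes $Q$ of side $R$,
\[
\av{\mathcal H_Rf}_{Q,u}\lesssim R^{-\delta}\av f^\ast_{Q,r}.
\]
\end{lemma}

\begin{proof}
Define $\vartheta>0$ by $1/u=\vartheta+(1-\vartheta)/3$, and put
\[
\gamma=10^{-7}\min\{1,r-2\},\qquad\gamma'=\vartheta\gamma/200,\qquad N=R^{\gamma/2}.
\]
We may assume that $Q=[0,R)^4$ and $\av f^\ast_{Q,r}=1$. By \eqref{e:Pi}, the part of $f$ outside $\Omega$ contributes $O(R^{-1})$ on $Q$. So assume that $f$ is supported on $\Omega$. Write $f=f_1+f_2$, where $f_1$ is the part on which $|f|\le R^{10^{-6}}$. Then
\[
\av{f_1}_{\Omega,2}\le1,\qquad\av{f_2}_{\Omega,2}\le R^{-10^{-6}(r-2)/2}\le R^{-5\gamma}.
\]
In the term with $W'_\lambda$, the function $f_1$ contributes $O(R^{-1/2})$ by \eqref{e:W'}. The function $f_2$ contributes $O(R^{\eps-5\gamma})$ by Lemma~\ref{l:23}.

For each frequency $\beta$ in \eqref{e:nu}, let
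\[
F_{j,\beta}(x)=e(-\beta\cdot x)\,(f_j-\Pi_R\ast f_j)(x)\prod_{i=1}^4\psi(x_i/R),\qquad F_\beta=F_{1,\beta}+F_{2,\beta}.
\]
These functions are supported on $\Omega$, and on $Q$ we have
\begin{equation}\label{e:modulate}
|W_\lambda\ast(f-\Pi_R\ast f)|\lesssim\sum_\beta|\nu_\beta|\,S_RF_\beta.
\end{equation}
Since $0\le\widehat{\Pi_R}\le1$, we have $\|F_{j,\beta}\|_2\le\|f_j\|_2$. By \eqref{e:Pi}, $\|F_{1,\beta}\|_\infty\lesssim P^5R^{10^{-6}}\le R^{2\cdot10^{-6}}$.

If $\xi\in\mathfrak M$, then $\xi-\beta$ is within $N/R$ of a fraction with denominator at most $ND\le P$. So $1-\widehat{\Pi_R}$ vanishes within distance $P/(2R)$ of $\xi-\beta$. The Fourier transform of the cutoff decays rapidly at scale $1/R$, and therefore $\widehat{F_{1,\beta}}=O(1)$ on $\mathfrak M$.

Apply Theorem~\ref{t:smooth} to $F_{1,\beta}$, and Lemma~\ref{l:23} to $F_{2,\beta}$ and to $F_\beta$. This gives
\[
\av{S_RF_\beta}_{\Omega,1}\lesssim R^{\eps-\gamma/32},\qquad\av{S_RF_\beta}_{\Omega,3}\lesssim R^\eps.
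\]
By H\"older's inequality, $\av{S_RF_\beta}_{\Omega,u}\lesssim R^{\eps-\vartheta\gamma/32}$. The sum in \eqref{e:modulate} costs $R^{3\gamma'+\eps}$ by \eqref{e:nu}, and $3\gamma'<\vartheta\gamma/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fixed}]
We may assume that $f\ge0$ is supported on $3Q$, so that $\av f^\ast_{Q,r}\lesssim\av f_{3Q,r}$. We may also assume that $R$ is large, since bounded scales are trivial. For $x\in Q$ and $\lambda\in\Lambda_R$, inequalities \eqref{e:major} and \eqref{e:approx} give
\begin{equation}\label{e:HL}
\A_\lambda f(x)\le\mathcal H_Rf(x)+\sum_{M,B}|L^{M,B}_\lambda\ast f(x)|+C\av f^\ast_{Q,1}.
\end{equation}
Suppose first that $2\le u<3$. Lemma~\ref{l:high} controls the first term. For each $M$ and $B$, interpolate between the $\ell^2$ bound \eqref{e:L2} and the pointwise bound \eqref{e:Linf}, using H\"older's inequality. The constants can be summed:
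\begin{equation}\label{e:sum}
\sum_{M,B}\bigl(M^{-1/2+\eps}B^{-1}\bigr)^{2/u}\bigl(M^{1+\eps}B^{1/2}\bigr)^{1-2/u}=\sum_{M,B}M^{1-3/u+\eps}B^{1/2-3/u}<\infty.
\end{equation}
This proves the theorem for $2\le u<3$, and hence for all $u<3$.

For general $u<3r/2$, choose $2<r_0\le r$ with $ur_0/r<3$. Since $\A_\lambda\one\lesssim1$, H\"older's inequality gives
\begin{equation}\label{e:jensen}
\A_\lambda f\lesssim\bigl(\A_\lambda(f^{r/r_0})\bigr)^{r_0/r}.
\end{equation}
Apply the case already proved to $f^{r/r_0}$, with exponents $r_0$ and $ur_0/r$.
\end{proof}

\section{Sparse Bound}

Let $E$ be a dyadic cube of side $\ell(E)$, let $f\ge0$ be supported on $3E$, and fix a constant $C_0$. Call a function $\tau:E\to\{1,\dots,\ell(E)^2\}$ \emph{admissible} if, whenever $\tau(x)\in\Lambda_R$, the dyadic cube $Q$ of side $R$ containing $x$ satisfies
\begin{equation}\label{e:adm}
\av f^\ast_{Q,r}\le C_0\av f_{3E,r}.
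\end{equation}

\begin{lemma}\label{l:stop}
Let $2<r<\infty$ and $1\le u<3r/2$. If $\tau$ is admissible, then $\av{\A_\tau f}_{E,u}\lesssim\av f_{3E,r}$, with a constant depending only on $r$, $u$ and $C_0$.
\end{lemma}

\begin{proof}
The function $\tau$ is also admissible for $f^{r/r_0}$ and the exponent $r_0$, with constant $C_0^{r/r_0}$. So by \eqref{e:jensen} we may assume that $2\le u<3$. Normalize $\av f_{3E,r}=1$.

By \eqref{e:adm}, the points where $\tau$ has bounded size contribute $O(1)$. At the other points we use \eqref{e:HL}, which is valid for every $f\ge0$. Its last term is $O(1)$ by \eqref{e:adm}. For the High term, apply Lemma~\ref{l:high} to each dyadic cube of side $R$ that meets $\{\tau\in\Lambda_R\}$. This gives
\[
\sum_R\av{\one_{\tau\in\Lambda_R}\mathcal H_Rf}_{E,u}\lesssim\sum_RR^{-\delta}\lesssim1.
\]
For the other terms, \eqref{e:L2}, \eqref{e:Linf} and \eqref{e:adm} give
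\[
\av{L^{M,B}_\tau\ast f}_{E,2}\lesssim M^{-1/2+\eps}B^{-1},\qquad\sup_E|L^{M,B}_\tau\ast f|\lesssim M^{1+\eps}B^{1/2}.
\]
We conclude by \eqref{e:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sparse}]
Let $f,g\ge0$. For a dyadic cube $E$, set $\A^\ast_Ef=\one_E\max_{\lambda\le\ell(E)^2}\A_\lambda f$. This depends only on $f\one_{3E}$. Let $\mathcal Q(E)$ be the maximal dyadic cubes $Q\subset E$ for which \eqref{e:adm} fails for $f\one_{3E}$. If $C_0$ is large, the Hardy--Littlewood theorem shows that they cover at most half of $E$. Let $\tau(x)$ maximize $\A_\lambda f(x)$ among the $\lambda$ that are allowed at $x$ by \eqref{e:adm}. Then
\[
\A^\ast_Ef\le\one_E\A_\tau f+\sum_{Q\in\mathcal Q(E)}\A^\ast_Qf.
\]
By Lemma~\ref{l:stop} with $u=s'$,
\[
(\A^\ast_Ef,g)\le C\av f_{3E,r}\av g_{E,s}|E|+\sum_{Q\in\mathcal Q(E)}(\A^\ast_Qf,g).
\]
Iterate this inequality. The process ends because the side lengths decrease. The cubes that occur form a sparse family, with $G_E=E\setminus\bigcup\mathcal Q(E)$. To start, take the sixteen dyadic cubes of a common large side with a corner at the origin. Since $f$ and $g$ are finitely supported, $\A^\ast f=\sum_E\A^\ast_Ef$ on the support of $g$.
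\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
For $r<p<s'$, an $(r,s)$ sparse bound implies boundedness on $\ell^p(w)$ for all $w\in A_{p/r}\cap RH_{(s'/p)'}$; see \cite[Section 6]{BFP}. Given $2<p<\infty$, choose $2<r<p<s'<3r/2$ and $w=1$. The case $p=\infty$ is the bound $\A_\lambda\one\lesssim1$. For the weighted statement take $s'=3$, and recall that a weight in $A_{p/2}$ lies in $A_{p/r}$ for some $r>2$.

Conversely, let $f=\one_{\{0\}}$. There are $\gtrsim(R/\log R)^4$ points of $\mathbb P^4$ in $[R,2R]^4$. At each such point $x$, the choice $\lambda=|x|^2$ gives $\A^\ast f(x)\gtrsim(\log R)^4/(R^2\log\log R)$. Hence $\A^\ast f\notin\ell^2$, and $\A^\ast$ is unbounded on $\ell^p$ for $p\le2$.
\end{proof}

\begin{remark}
With $\nu=1$ and $W'_\lambda=0$, the proofs apply to the full spheres $\phi(\lambda)\lambda^{-2}\sigma_\lambda$. For $4\nmid\lambda$, Jacobi's formula shows that these kernels have mass comparable to one, which covers the setting of \cite[Conjecture 1]{Hu}.
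\end{remark}

\begin{thebibliography}{99}

\bibitem{An} T.~C. Anderson, \emph{Quantitative $l^p$-improving for discrete spherical averages along the primes}, arXiv:1812.05592.

\bibitem{ACHK} T.~C. Anderson, B. Cook, K. Hughes and A. Kumchev, \emph{On the ergodic Waring--Goldbach problem}, J. Funct. Anal. \textbf{282} (2022); arXiv:1703.02713.

\bibitem{BFP} F. Bernicot, D. Frey and S. Petermichl, \emph{Sharp weighted norm estimates beyond Calder\'on--Zygmund theory}, Anal. PDE \textbf{9} (2016), 1079--1113.

\bibitem{B} J. Bourgain, \emph{An approach to pointwise ergodic theorems}, Lecture Notes in Math. \textbf{1317}, Springer, 1988, 204--223.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.

\bibitem{GT} B. Green and T. Tao, \emph{Restriction theory of the Selberg sieve, with applications}, J. Th\'eor. Nombres Bordeaux \textbf{18} (2006), 147--182.

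\bibitem{HKLY} R. Han, B. Krause, M.~T. Lacey and F. Yang, \emph{Averages along the primes: improving and sparse bounds}, Concr. Oper. \textbf{7} (2020); arXiv:1909.02883.

\bibitem{HNW} M. Hormozi, J. Niksi\'nski and B. Wr\'obel, \emph{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, arXiv:2609.10763.

\bibitem{Hua} L.~K. Hua, \emph{Some results in the additive prime-number theory}, Quart. J. Math. Oxford \textbf{9} (1938), 68--80.

\bibitem{Hu} K. Hughes, \emph{$\ell^p$-improving for discrete spherical averages}, arXiv:1804.09260.

\bibitem{J} M. Jutila, \emph{A variant of the circle method}, in Sieve Methods, Exponential Sums, and their Applications in Number Theory, Cambridge Univ. Press, 1997, 245--254.

\bibitem{K} R. Kesler, \emph{$\ell^p(\Z^d)$-improving properties and sparse bounds for discrete spherical maximal averages}, arXiv:1805.09925.

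\bibitem{KLM} R. Kesler, M.~T. Lacey and D. Mena, \emph{Sparse bounds for the discrete spherical maximal functions}, Pure Appl. Anal. \textbf{2} (2020), 75--92.

\bibitem{LW} L.~H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{55} (1949), 961--962.

\bibitem{Ma} A. Magyar, \emph{On the distribution of lattice points on spheres and level surfaces of polynomials}, J. Number Theory \textbf{122} (2007), 69--83.

\bibitem{MSW} A. Magyar, E.~M. Stein and S. Wainger, \emph{Discrete analogues in harmonic analysis: spherical averages}, Ann. of Math. \textbf{155} (2002), 189--208.

\bibitem{Mu} R. Munshi, \emph{Shifted convolution sums for $GL(3)\times GL(2)$}, Duke Math. J. \textbf{162} (2013), 2345--2362.

\bibitem{T} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

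\bibitem{W} M. Wierdl, \emph{Pointwise ergodic theorem along the prime numbers}, Israel J. Math. \textbf{64} (1988), 315--336.

\bibitem{Four} \emph{Sums of four squares of primes}, preprint, arXiv:2612.18845.

\end{thebibliography}

\end{document}
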